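\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[linktocpage=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
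\newenvironment{introtheorem}[1]{\par\medskip\noindent\textbf{Theorem #1.}\itshape}{\par\medskip}

\title{Sharp bounds and the number of real lines on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which numbers of real lines occur on generic real complete intersections with finitely many lines. We prove that all the lines can be real, and that the cohomological lower bound, found for hypersurfaces by Finashin--Kharlamov and Okonek--Teleman, is attained. With the exception of two classical families of surfaces, every number of the correct parity between these bounds occurs. In particular, the possible numbers of real lines on a generic real quintic threefold are exactly $15,17,\dots,2875$. To make the lines real we introduce \emph{chains}, conditions on lines which can be degenerated repeatedly without creating multiplicities. The lower bound is reached by rescaling the weight spaces of a circle action.
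\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two generic instances of a real enumerative problem may have different numbers of solutions, and a complete answer consists of all the numbers which occur. This is the point of view of Feh\'er and Matszangosz \cite{FM}. Cohomology confines these numbers to an interval, whose ends are a signed count and the complex count, and in \cite{FM} circle actions are used to compute the signed count for a large class of problems. Such a calculation does not tell us whether the ends of the interval are reached, or whether there are gaps. Here is a classical case.

\begin{problem}\label{prob:quintic}
How many real lines lie on a generic real quintic threefold in $\PP^4$?
\end{problem}

If $S$ denotes the tautological bundle, then the number of complex lines is
\[ \int_{\Gr_2(\C^5)}c_6(\Sym^5S^*)=2875. \]
The circle acts on $\Sym^5\R^2$ with weights $1,3,5$, and this gives $1\cdot3\cdot5=15$ for the signed count of real lines. For cubic surfaces the corresponding bounds are $3$ and $27$, and Schl\"afli \cite{Sch} found that the list is $3,7,15,27$. Sottile asked in his survey \cite[Section 3]{So03} how many lines on a quintic threefold can be real.

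More generally, a generic hypersurface of degree $2n-1$ in $\PP^{n+1}$ contains finitely many lines. Finashin and Kharlamov \cite{FK} and Okonek and Teleman \cite{OT} proved that at least $(2n-1)!!=1\cdot3\cdots(2n-1)$ of them are real. In the logarithmic scale this is asymptotic to the square root of the complex count, and so is the average number of real lines \cite{BLLP}. Whether all the lines can be real for $n\ge3$ is recorded as an open question in \cite{ABM}. To our knowledge the sharpness of the lower bound was not known for $n\geq 3$ either.

We settle both questions, for all complete intersections, and find the whole list. Let $\dd=(d_1,\dots,d_k)$ satisfy
\begin{equation}\label{eq:dim}
d_i\ge2,\qquad \sum_{i=1}^k(d_i+1)=2n.
\end{equation}
Then a generic complete intersection of multidegree $\dd$ in $\PP^{n+1}$ contains a finite number $N(\dd)$ of complex lines. Put $M(\dd)=\prod_i d_i!!$ if all the $d_i$ are odd, and $M(\dd)=0$ otherwise. Our main result is

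\begin{introtheorem}{\ref{thm:max}}
There is a generic real complete intersection of multidegree $\dd$ in $\PP^{n+1}$ all of whose $N(\dd)$ lines are real.
\end{introtheorem}

At the other end of the interval we have

\begin{introtheorem}{\ref{thm:min}}
The smallest number of real lines on a generic real complete intersection of multidegree $\dd$ in $\PP^{n+1}$ is $M(\dd)$.
\end{introtheorem}

A wall-crossing argument then gives

\begin{introtheorem}{\ref{thm:list}}
If $\dd\ne(3),(2,2)$, then the numbers of real lines on generic real complete intersections of multidegree $\dd$ in $\PP^{n+1}$ are exactly
\[ M(\dd),\ M(\dd)+2,\ \dots,\ N(\dd)-2,\ N(\dd). \]
\end{introtheorem}

So the answer to Problem \ref{prob:quintic} is: any odd number from $15$ to $2875$.

The proof of Theorem \ref{thm:max} begins with a degeneration studied by Katz \cite{Ka} and Wu \cite{Wu}. Let $f=yF'+\eps F''$ with $y$ linear, and let $\eps\to0$. If a limiting line crosses the hyperplane $y=0$, then it lies on $F'=0$ and meets $y=F''=0$. If it lies in the hyperplane, then $F''+\mu F'=0$ on the line, for some linear form $\mu$. The second condition is of a new type, and the difficulty is to continue without creating multiplicities, since a multiple solution need not lift to real ones. Multiplicities do appear, for example, in the tropical count of the $2875$ lines by Mak and Ruddat \cite{MR}.

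We go on splitting all the forms, in order of increasing degree, and take a new hyperplane in every round. Then the only conditions which arise, apart from incidence conditions, are the \emph{chains}
\[ F_r+\mu_r\bigl(F_{r-1}+\mu_{r-1}(\cdots+\mu_1F_0)\cdots\bigr)=0. \]
All multiplicities are one, and a single sequence of degenerations serves all the subproblems at once. The solutions obtained are counted by a three-term recursion, and we check that it produces the top Chern class. The idea of proving reality by a sequence of multiplicity-free degenerations is that of Sottile \cite{So97} and Vakil \cite{Va} in Schubert calculus. Our last step is a version of Sottile's Pieri degeneration in which many problems are treated simultaneously. The hierarchy of small parameters was suggested by the floor decompositions of Brugall\'e and Mikhalkin \cite{BM}, although no tropical geometry is used below.

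\bigskip
\textbf{Structure of the paper.} Section \ref{sec:systems} defines chains and systems of conditions, and solves the recursion. Section \ref{sec:degenerations} contains the degeneration rules, which are the technical core. We combine them in Section \ref{sec:reality} to prove Theorem \ref{thm:max}. Section \ref{sec:lower}, which uses only the notation of Section \ref{sec:prelim}, proves Theorem \ref{thm:min}. In Section \ref{sec:applications} we derive the complete list and give examples and further consequences.

\section{Systems of conditions}\label{sec:systems}

\subsection{Preliminaries}\label{sec:prelim}

Let $V$ be a real vector space of dimension $n+2$. We identify $L\in\Gr_2(V)$ with the line $\PP(L)\subset\PP(V)$. Let $x_1,x_2$ be the Chern roots of $S^*$ over $\Gr_2(V_\C)$. The special Schubert classes are
\[ \si_{11}=x_1x_2,\qquad \si_j=\sum_{i=0}^jx_1^ix_2^{j-i},\qquad \si_{-1}=0. \]
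Recall that $\si_{11}$ is the class of the lines in a hyperplane, that $\si_j=0$ for $j>n$, that products of Schubert classes have non-negative integrals, and that
\begin{equation}\label{eq:pieri}
\si_a\si_b=\si_{a+b}+\si_{11}\si_{a-1}\si_{b-1}\qquad(a,b\ge0).
\end{equation}

A solution of $m$ equations in $m$ unknowns is \emph{simple} if the Jacobian is invertible there. Simplicity is preserved if we change the local coordinates, replace the equations by other generators of the same local ideal, or adjoin a new unknown together with an equation expressing it by the old ones. An algebraic system has finitely many simple solutions. By the implicit function theorem, simple real solutions persist under small real perturbations.

For $\dd$ as in \eqref{eq:dim} let $A=\bigoplus_i\Sym^{d_i}V^*$. An element $f=(f_1,\dots,f_k)\in A$ defines a section of $\E=\bigoplus_i\Sym^{d_i}S^*$, whose zeros are the lines on $X_f=\{f=0\}$. We call $f$ and $X_f$ \emph{generic} if all complex zeros of this section are simple. The sections coming from $A$ generate $\E$. So by Bertini's theorem the generic $f$ form a nonempty Zariski open set, and they have exactly
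\[ N(\dd)=\int_{\Gr_2(V_\C)}c_{2n}(\E) \]
complex lines (see \cite{DM}). The number of real lines is locally constant on this set. Therefore our results do not change if we also require $X_f$ to be smooth.

\subsection{The definition of systems}

Define polynomials $W_{e,r}$ in $\si_1$ and $\si_{11}$, for $e,r\ge0$, by $W_{0,1}=1$, $W_{0,r}=0$ for $r\ne1$, and
\begin{equation}\label{eq:rec}
W_{e,r}=(r+1)\si_{11}W_{e-1,r+1}+(e+r)\si_1W_{e-1,r}+(e+r)W_{e-1,r-1}\qquad(e\ge1),
\end{equation}
where $W_{e,-1}=0$. They have non-negative coefficients, and $W_{e,r}$ is homogeneous of degree $e-r+1$ in $x_1,x_2$. Note that $W_{1,0}=\si_{11}$.

An \emph{alphabet} is a finite set of symbols, called \emph{letters}, each with a degree $\ge0$. A \emph{value} of the alphabet assigns to each letter a form of that degree on $V$. We write the same symbol for a letter, its value, and the restriction of the value to a line $L$.

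\begin{definition}\label{def:conditions}
We consider three kinds of \emph{conditions} on a line $L$. Each of them has auxiliary unknowns, equations and a \emph{class}.
\begin{itemize}
\item[i)] Let $E$ be a nonempty set of letters of positive degree. The \emph{point condition} $P(E)$ has an unknown point $p\in\PP(L)$ and the equations $F(p)=0$, $F\in E$. Its class is $\bigl(\prod_{F\in E}\deg F\bigr)\si_{|E|-1}$.
\item[ii)] Let $F_0,\dots,F_r$ be letters with $\deg F_j=e+j$. The \emph{chain} $C(F_0,\dots,F_r)$ has unknowns $\mu_1,\dots,\mu_r\in L^*$. Define forms on $L$ by
\begin{equation}\label{eq:horner}
R_0=F_0,\qquad R_j=F_j+\mu_jR_{j-1}.
\end{equation}
The equations are the $e+r+1$ coefficients of $R_r$. The class is $W_{e,r}$.
\item[iii)] Let $e\ge1$ and $1\le a\le r$. The \emph{partially split chain}
\[ C_a=C(yF_0',\dots,yF_{a-1}',F_a,\dots,F_r) \]
is obtained from ii) by replacing $F_j$ with $yF'_j$ for $j<a$. Here $y$ is a linear letter and $F_j'$ is a letter of degree $e+j-1$. Its class is
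\[ (r+1-a)\si_{11}W_{e-1,r+1}+(e+r)\si_1W_{e-1,r}+\delta\,(e+r)W_{e-1,r-1}, \]
where $\delta=1$ if $a<r$ and $\delta=0$ if $a=r$.
\end{itemize}
In ii) and iii) we call $F_r$ the \emph{last letter}. The \emph{codimension} of a condition is the number of its equations minus the number of its auxiliary unknowns.
\end{definition}

For $a=0$ the formula of iii) gives $W_{e,r}$, so we also write $C_0$ for the chain of ii). The chain $C(f)$ says that $f|_L=0$. The classes are only a device for counting. We do not assume that they have any geometric meaning.

\begin{definition}
A \emph{system} $\Si$ is a finite set of conditions on the same line $L$, no two of which share a letter, and whose codimensions add up to $2n$. A \emph{solution} consists of $L$ and all the auxiliary unknowns. The \emph{expected number} $N(\Si)\ge0$ is the integral over $\Gr_2(V_\C)$ of the product of the classes.

A finite family $\FF$ of systems in a common alphabet is \emph{realizable} if there is a real value of the alphabet for which every $\Si\in\FF$ has at least $N(\Si)$ simple real solutions.
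\end{definition}

The values with this property form an open set. Different systems of a family may share letters. We write a system as the product of its conditions.

\subsection{Main properties}

The first property identifies the expected number of $C(f_1)\cdots C(f_k)$ with $N(\dd)$.

\begin{proposition}\label{prop:chern}
For $d\ge1$ we have
\[ W_{d,0}=\prod_{i=0}^d\bigl(ix_1+(d-i)x_2\bigr)=c_{d+1}(\Sym^dS^*). \]
\end{proposition}

\begin{proof}
We compute with power series in $t$ over $\Q(x_1,x_2)$, and write $[t^m]$ for the coefficient of $t^m$. Put $w_e=\sum_rW_{e,r}t^r$, $w_{-1}=1$ and $K=t^2+\si_1t+\si_{11}$. The definition of $W_{e,r}$ says that
\[ w_e=Kw_{e-1}'+\bigl((e+1)t+e\si_1\bigr)w_{e-1}\qquad(e\ge0). \]
Let
\[ \alpha=\frac{dx_2}{x_2-x_1},\qquad g=\Bigl(1+\frac t{x_1}\Bigr)^{\alpha}\Bigl(1+\frac t{x_2}\Bigr)^{d-\alpha}, \]
so that $Kg'=d(t+\si_1)g$. For $0\le e\le d$ put $m=d-e$ and $h=gw_{e-1}$. Then
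\[ gw_e=Kh'+\bigl((1-m)t-m\si_1\bigr)h. \]
In the coefficient of $t^m$ on the right, the terms with $[t^{m-1}]h$ and $[t^m]h$ cancel. Hence
\[ [t^m](gw_e)=(m+1)\si_{11}\,[t^{m+1}](gw_{e-1}). \]
Applying this for $e=d,d-1,\dots,0$ we get $W_{d,0}=(d+1)!\,\si_{11}^{d+1}\,[t^{d+1}]g$. From the identity
\[ \binom\alpha i\binom{d-\alpha}{d+1-i}=(-1)^{d+1-i}\binom{d+1}i\binom\alpha{d+1} \]
we obtain $[t^{d+1}]g=\binom\alpha{d+1}(x_1^{-1}-x_2^{-1})^{d+1}$. Therefore
\[ W_{d,0}=\prod_{i=0}^d(\alpha-i)(x_2-x_1)=\prod_{i=0}^d\bigl(ix_1+(d-i)x_2\bigr).\qedhere \]
\end{proof}

\begin{example}\label{ex:quintic}
The recursion gives
\[ W_{4,0}=96\si_1^3\si_{11}+128\si_1\si_{11}^2,\qquad W_{4,1}=120\si_1^4+810\si_1^2\si_{11}+225\si_{11}^2. \]
On $\Gr_2(\C^5)$ the integrals of $\si_1^4\si_{11}$, $\si_1^2\si_{11}^2$ and $\si_{11}^3$ are $2$, $1$ and $1$. So the equation $W_{5,0}=\si_{11}W_{4,1}+5\si_1W_{4,0}$ becomes $2875=1275+1600$. This is the distribution of the lines of a quintic between a hyperplane and a quartic, found in \cite{Ka}.
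\end{example}

We say that a statement holds for \emph{general} values if it holds outside a proper algebraic subset. Every nonempty open set of real values contains general ones.

\begin{lemma}[Genericity lemma]\label{lem:generic}
For a general value of the alphabet, every solution of a system $\Si$ has the following properties.
\begin{itemize}
\item[(a)] The points of different point conditions are different.
\item[(b)] A letter not used in $\Si$ vanishes at none of these points.
\item[(c)] If $y$ is a linear letter which is not the last letter of a chain, then $y|_L\ne0$.
\item[(d)] Let $y$ be a linear letter not used in $\Si$. If $F\ne y$ is a letter which is either not used or used in a point condition, then $F$ does not vanish at the zero of $y$ on $\PP(L)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $I$ be the complex variety of pairs consisting of a value and a solution. A point of $I$ can be built as follows. Choose $L$ and the auxiliary unknowns arbitrarily. Choose the letters which are not last letters of chains; the only restriction is that a letter of a point condition vanishes at the corresponding point. Finally choose the last letters, whose restrictions to $L$ are now prescribed by the equations $R_r=0$.

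So $I$ is a tower of affine bundles over the irreducible variety of unknowns. Thus it is irreducible, and its dimension is that of the space of values. Each of (a)--(d) defines an open subset of $I$, which is nonempty by the description above. The complement has smaller dimension, so it does not dominate the space of values.
\end{proof}

\section{Degenerations}\label{sec:degenerations}

\subsection{Splitting a letter}

Let $y$ be a linear letter and let $F\ne y$ be a letter of positive degree. To \emph{split $F$ along $y$} is to replace $F$ in the alphabet by two new letters $F'$ and $F''$, of degrees $\deg F-1$ and $\deg F$. A value of the new alphabet and a real number $\eps$ determine a value of the old one by
\begin{equation}\label{eq:split}
F=yF'+\eps F''.
\end{equation}

\begin{definition}\label{def:degeneration}
Let $\Si$ be a system in the old alphabet and $\Si_1,\dots,\Si_m$ systems in the new one. We write $\Si\leadsto\Si_1+\dots+\Si_m$ if
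\begin{itemize}
\item $N(\Si)=N(\Si_1)+\dots+N(\Si_m)$, and
\item for a general real value of the new alphabet and all sufficiently small $\eps\ne0$, the system $\Si$ has at least as many simple real solutions as $\Si_1,\dots,\Si_m$ have together.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:reduction}
Fix a splitting. Suppose that every $\Si\in\FF$ satisfies $\Si\leadsto\Si_1+\dots+\Si_m$ with all the $\Si_i$ in a realizable family $\FF'$. Then $\FF$ is realizable.
\end{lemma}

\begin{proof}
Choose a general value in the open set which realizes $\FF'$. Since $\FF$ is finite, one small $\eps$ works for all of its members.
\end{proof}

Realizability is not affected by adding or removing unused letters, or by discarding systems with expected number $0$. If $F$ is not used in $\Si$, then $\Si\leadsto\Si$. In the rules below we display only the conditions which change. The other conditions of the system are copied into every term, and their equations are carried along unchanged in the proofs.

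\subsection{Degenerations of chains}

\begin{lemma}[Chain lemma]\label{lem:chain}
Let $e\ge1$ and $0\le a\le r$. Suppose that $\Si$ contains
\[ C_a=C(yF_0',\dots,yF_{a-1}',F_a,\dots,F_r), \]
and that no other condition of $\Si$ uses $y$. Split $F_a$ along $y$. Then $\Si\leadsto$ the sum of those of the following systems which are defined:
\[
\begin{array}{lll}
\Si_{\rm in}: & C(y)\,C(F_0',\dots,F_a',F_a'',F_{a+1},\dots,F_r) & \text{always},\\[2pt]
\Si_{\rm next}: & C_{a+1} & \text{if } a<r,\\[2pt]
\Si_{\rm drop}: & C(F_0',\dots,F_{r-1}')\,P(\{F_r\}) & \text{if } a=r-1,\\[2pt]
\Si_{\rm out}: & C(F_0',\dots,F_r')\,P(\{y,F_r''\}) & \text{if } a=r.
\end{array}
\]
\end{lemma}

\begin{proof}
Put $D=e+r$. The displayed parts of $\Si_{\rm in}$, $\Si_{\rm drop}$ and $\Si_{\rm out}$ have classes $\si_{11}W_{e-1,r+1}$, $DW_{e-1,r-1}$ and $D\si_1W_{e-1,r}$. So the expected numbers add up by Definition \ref{def:conditions} iii).

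Let $R'$ be the form obtained from $F_0',\dots,F_a'$ and $\mu_1,\dots,\mu_a$ by the recursion \eqref{eq:horner}. After the substitution \eqref{eq:split} we have
\begin{equation}\label{eq:Ra}
R_a=yR'+\eps F_a''.
\end{equation}
For each of the four systems we rewrite $\Si$, for $\eps\ne0$, in a form which depends smoothly on $\eps$ and specializes to that system at $\eps=0$. The implicit function theorem then lifts its simple real solutions injectively to simple real solutions of $\Si$.

\smallskip
\emph{The system $\Si_{\rm next}$.} This is $\Si$ at $\eps=0$, so no rewriting is needed.

\smallskip
\emph{The system $\Si_{\rm in}$.} Adjoin an unknown $\lambda\in L^*$ and the equation $y|_L=\eps\lambda$. Modulo this equation, \eqref{eq:Ra} reads $R_a=\eps(F_a''+\lambda R')$. If $a=r$, divide the equation $R_r=0$ by $\eps$. If $a<r$, use $\eps\mu_{a+1}$ as an unknown in place of $\mu_{a+1}$. In both cases we get exactly the equations of the chain $C(F_0',\dots,F_a',F_a'',F_{a+1},\dots,F_r)$, with $\lambda$ as the multiplier between $F_a'$ and $F_a''$. The remaining equation $y|_L=\eps\lambda$ becomes $C(y)$ at $\eps=0$.

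\smallskip
At the solutions of the last two systems $y|_L\ne0$, by Lemma \ref{lem:generic} (c). Choose $u\in V^*$ such that $u,y$ is a basis of $L^*$ at each of their finitely many simple real solutions. For $L$ near such a solution let $q\in L$ be the vector with $u(q)=1$ and $y(q)=0$. A form $U$ of degree $m\ge1$ on $L$ has a unique decomposition
\[ U=U(q)u^m+yU^\flat. \]

\smallskip
\emph{The system $\Si_{\rm out}$.} Here $a=r$, and \eqref{eq:Ra} gives
\[ R_r=\eps F_r''(q)u^D+y\bigl(R'+\eps(F_r'')^\flat\bigr). \]
So $R_r=0$ is equivalent to
\[ F_r''(q)=0,\qquad R'+\eps(F_r'')^\flat=0. \]
At $\eps=0$ this is $\Si_{\rm out}$, with the point of $P(\{y,F_r''\})$ eliminated by means of $y(q)=0$.

\smallskip
\emph{The system $\Si_{\rm drop}$.} Here $a=r-1$. Replace the unknown $\mu_r$ by two scalar unknowns $b\ne0$ and $t$, through
\[ \mu_r=\eps^{-1}b\,(u-ty). \]
Let $p\in L$ be the vector with $u(p)=t$ and $y(p)=1$. Dividing with remainder, write $F_r=F_r(p)y^D+(u-ty)U$, so that $U(q)=F_r(q)$. By \eqref{eq:Ra},
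\begin{multline*}
R_r=F_r(p)\,y^D+\bigl(F_r(q)+bF_a''(q)\bigr)(u-ty)u^{D-1}\\
+(u-ty)\,y\,\bigl(U^\flat+b(F_a'')^\flat+\eps^{-1}bR'\bigr).
\end{multline*}
The three terms lie in complementary subspaces of $\Sym^DL^*$. So $R_r=0$ is equivalent to
\begin{equation}\label{eq:drop}
F_r(p)=0,\qquad F_r(q)+bF_a''(q)=0,\qquad R'+\eps\bigl((F_a'')^\flat+b^{-1}U^\flat\bigr)=0.
\end{equation}
At $\eps=0$ the first and third equations are those of $\Si_{\rm drop}$. This system uses neither $y$ nor $F_a''$. So at each of its solutions, Lemma \ref{lem:generic} (b) shows that the point of $P(\{F_r\})$ lies in the chart $y\ne0$, and (d) shows that $F_r(q)\ne0$ and $F_a''(q)\ne0$. Hence the second equation has a simple solution $b\ne0$, and we obtain a simple solution of \eqref{eq:drop} at $\eps=0$.

\smallskip
It remains to see that lifts from different systems are different. As $\eps\to0$, the line of a lift from $\Si_{\rm in}$ tends to a line in the hyperplane $y=0$. By Lemma \ref{lem:generic} (c) this does not happen for the other three. The unknown $\mu_r$ is bounded along a lift from $\Si_{\rm next}$ and unbounded along a lift from $\Si_{\rm drop}$. Finally, $\Si_{\rm out}$ does not occur together with either of these two.
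\end{proof}

\subsection{Degenerations of incidence conditions}

To shorten the notation we write, for instance, $P(E,F)$ for $P(E\cup\{F\})$. Here $E$ may be empty.

\begin{lemma}[Incidence lemma]\label{lem:incidence}
Suppose that $\Si$ contains no partially split chain, and split a letter $F$ used in $\Si$ along $y$. Then the following rules hold.
\begin{itemize}
\item[(1)] If $\Si$ contains $C(y)$, then $\Si\leadsto$ the same system with $F''$ in place of $F$.
\item[(2)] If $y$ is not used in $\Si$, then $P(E,F)\leadsto P(E,F')+P(E,y)$.
\item[(3)] $P(E,y,F)\leadsto P(E,y,F'')$.
\item[(4)] $P(E,F)P(E',y)\leadsto P(E,F')P(E',y)+P(E\cup E',y)+C(y)P(E)P(E')$.
\item[(5)] If $F$ is linear and $y$ is not used in $\Si$, then $C(F)\leadsto C(y)$.
\item[(6)] If $F$ is linear, then $C(F)P(E,y)\leadsto C(y)P(E,F'')$.
\end{itemize}
In (2) and (4) the term with $F'$ is omitted if $\deg F=1$. The last term of (4) is omitted if $E$ or $E'$ is empty.
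\end{lemma}

\begin{proof}
The expected numbers add up in (4) by \eqref{eq:pieri}, with $a=|E|$ and $b=|E'|$. In the other cases this is immediate.

In (1) and (3) the other equations allow us to replace $F$ by $\eps F''$. Multiplying a letter by a nonzero constant gives an equivalent system; in a chain one rescales the adjacent multipliers.

In (2) the equation $F(p)=0$ becomes $y(p)F'(p)=0$ at $\eps=0$. By Lemma \ref{lem:generic} (b), exactly one factor vanishes at a solution of either term. So the simple solutions of the two terms are distinct simple solutions of $\Si$ at $\eps=0$, and they persist for small $\eps$.

In (4) let $p$ and $q$ be the two points. Near a given solution choose a local frame $v,w$ of $S$ such that $p=v+t_pw$ and $q=v+t_qw$. Modulo the equation $y(q)=0$, the equation $F(p)=0$ at $\eps=0$ is
\[ F'(p)\cdot(t_p-t_q)\cdot y(w)=0. \]
Keeping only the first, second or third factor gives the three terms of the rule, in this order. For the third, note that $y(q)=y(w)=0$ means $y|_L=0$. By Lemma \ref{lem:generic} (a)--(c), at a solution of any term the other two factors are nonzero. We conclude as in (2).

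In (5) and (6) the letter $F'$ is a constant, which is nonzero for a general value. Hence $C(F)$ becomes $C(y)$ at $\eps=0$, which proves (5). In (6) let $q$ be the point. For $\eps\ne0$ and modulo $F|_L=0$, the equation $y(q)=0$ is equivalent to $F''(q)=0$. We make this replacement first and then put $\eps=0$.
\end{proof}

\section{The reality theorem}\label{sec:reality}

\begin{theorem}\label{thm:max}
Let $\dd$ satisfy \eqref{eq:dim}. There is a generic real complete intersection of multidegree $\dd$ in $\PP^{n+1}$ all of whose $N(\dd)$ lines are real.
\end{theorem}

In the proofs we apply a splitting to a whole family, replacing each system by the terms given in Section \ref{sec:degenerations}. By Lemma \ref{lem:reduction} it is enough to realize the resulting family.

\subsection{Linear systems}

Call a system \emph{linear} if it uses only linear letters. Such a system consists of point conditions and chains $C(z)$, so it is a Schubert problem. A single Schubert problem on lines can have all its solutions real by \cite{So97}. We need this for many problems at once, formed from the same hyperplanes.

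\begin{proposition}\label{prop:linear}
Every finite family of linear systems is realizable.
\end{proposition}

\begin{proof}
We use induction on $n=\dim V-2$. If $n=0$, then $L=V$, and a linear system consists of conditions $P(\{z\})$. Its expected number is $1$, and it has a simple real solution whenever its letters are nonzero.

Let $n\ge1$, and remove the unused letters. Add a new linear letter $y$, and split each of the old letters along $y$, one after the other. At every step each system either does not use the letter being split, or falls under one of the rules of Lemma \ref{lem:incidence}. All the terms are again linear systems. Once $C(y)$ appears in a system, it stays there.

By rules (2)--(6), the following holds throughout for the systems which do not contain $C(y)$: every condition other than the point condition containing $y$ is an original condition, none of whose letters has been split yet. So at the end such a system consists of a single point condition. Its class is $\si_{2n}=0$, and we discard it.

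Every remaining system has the form $C(y)\Si'$. Fix a nonzero real value of $y$, and regard $\Si'$ as a linear system on $\ker y$. It has the same simple solutions as $C(y)\Si'$. It also has the same expected number, because $\si_{11}$ is the class of $\Gr_2(\ker y)$. By induction the family of all the $\Si'$ is realized by some linear forms on $\ker y$. Extend these forms to $V$ in any way.
\end{proof}

\subsection{Elimination of chains}

\begin{proposition}\label{prop:general}
Let $\Si$ be a system consisting of point conditions and of chains $C(f)$ with a single letter of positive degree. Then the family $\{\Si\}$ is realizable.
\end{proposition}

\begin{proof}
Let $C(f)$ be a chain of $\Si$ with $d=\deg f\ge2$. We first eliminate this chain. Declare $f$ to be \emph{active} and all other letters inactive. When an active letter is split, both new letters are active. We perform $d$ \emph{rounds}, labelled by $e=d,d-1,\dots,1$. In each round we add a new inactive linear letter $y$. Then we split along $y$ all the active letters which were in the alphabet at the start of the round, \emph{in order of non-decreasing degree}.

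We claim that at the start of round $e$, and with $e=0$ after the last round, all active letters have degree at least $e$ and every system of the family has the following property.
\begin{itemize}
\item[$(*_e)$] It contains a chain $C(F_0,\dots,F_r)$ of active letters with $\deg F_0=e$. Every other active letter which it uses lies in a point condition and has degree greater than $e+r$. Its other conditions are point conditions, chains $C(z)$ with $z$ linear and inactive, and the chains of $\Si$ not yet treated.
\end{itemize}
This is clear for $e=d$. The degree bound for the alphabet is preserved, since each active letter is split once in a round. Suppose that a system satisfies $(*_e)$ with $e\ge1$, and follow it through the round.

Among the letters which it uses, $F_0,F_1,\dots,F_r$ are split first, and in this order. So no other condition uses $y$ while the chain passes through the states $C_0,C_1,\dots$, and Lemma \ref{lem:chain} applies. This continues until we take one of the terms $\Si_{\rm in}$, $\Si_{\rm out}$ or $\Si_{\rm drop}$. In each case the new chain starts in degree $e-1$.
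\begin{itemize}
\item After $\Si_{\rm in}$ the last letter of the chain has degree $e+r$. The rest of the round is governed by rule (1) of Lemma \ref{lem:incidence}, which changes no degrees. So the active letters in point conditions still have degree greater than $e+r$.
\item After $\Si_{\rm out}$ the last letter has degree $e+r-1$. The letters of the chain are new, and so is the letter $F_r''$ of degree $e+r$; these are not split again in this round. The other active letters used lie in point conditions and are handled by rules (1)--(4). Each of them disappears or is replaced by a letter whose degree is smaller by at most one. So all active letters in point conditions end up with degree at least $e+r$.
\item After $\Si_{\rm drop}$ the chain consists of new letters, and the last one has degree $e+r-2$. The active letters in point conditions, which now include $F_r$, have degree at least $e+r$. They are handled by rules (1)--(4), and end up with degree at least $e+r-1$.
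\end{itemize}
Thus $(*_{e-1})$ holds at the end of the round, and the claim is proved.

After the last round the active chain has class $W_{0,r}$. If $r\ne1$, the expected number is $0$ and we discard the system. If $r=1$, the class is $1$ and the equation is $F_1+\mu_1F_0=0$, where $F_0$ is a constant. For $F_0\ne0$ this merely determines $\mu_1$, so we may delete the chain.

Now declare all letters inactive, and treat the next chain of $\Si$ of degree at least $2$ in the same way. That chain is present in every system of the family, so $(*_e)$ holds again at the start. When all these chains are eliminated, every system consists of point conditions and chains $C(z)$ with $z$ linear.

Finally, suppose that a letter $F$ of degree at least $2$ is still used. Split it along a new linear letter. By rule (2), $F$ gets replaced by $F'$ or by the new linear letter, while $F''$ is not used and can be removed. After finitely many such steps all systems are linear, and Proposition \ref{prop:linear} applies.
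\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
The system $C(f_1)\cdots C(f_k)$ has no auxiliary unknowns, and its solutions are the lines on $X_f$. By Proposition \ref{prop:chern} its expected number is $N(\dd)$. By Proposition \ref{prop:general} there is a nonempty open set of real $f$ with at least $N(\dd)$ real lines. This set contains a generic $f$, which has exactly $N(\dd)$ complex lines.
\end{proof}

\begin{remark}
The ordering of $\R$ played no role. We used the implicit function theorem and the Zariski density of nonempty open sets. So the same proof gives, for every prime $p$, a generic complete intersection over $\Q_p$ all of whose lines are defined over $\Q_p$.
\end{remark}

\section{The lower bound}\label{sec:lower}

\subsection{Weight decomposition}

We recall the description of $\E$ given in \cite{FK}. Fix a Euclidean norm on $V$, and let $Q\subset\PP(V_\C)$ be the $n$-dimensional quadric defined by the form $\|x\|^2$. To an oriented plane with positive orthonormal basis $v,w$ we assign the class of $\zeta=(v-iw)/2$. This identifies the Grassmannian of oriented planes with $Q$.

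A real form $f$ of odd degree $d$ has a Fourier expansion on the unit circle of the plane:
\[ f(v\cos\theta+w\sin\theta)=f(\zeta e^{i\theta}+\bar\zeta e^{-i\theta})=\sum_{j\text{ odd},\ |j|\le d}\hat f(j)\,e^{ij\theta}. \]
The coefficients $\hat f(-j)$ and $\hat f(j)$ are conjugate. If a rotation of the basis multiplies $\zeta$ by $e^{i\phi}$, then it multiplies $\hat f(j)$ by $e^{ij\phi}$. So the coefficients with $j>0$ give an isomorphism of smooth real vector bundles over $Q$,
\begin{equation}\label{eq:weights}
\Sym^dS^*\cong\mathcal O(1)\oplus\mathcal O(3)\oplus\dots\oplus\mathcal O(d).
\end{equation}
In the terminology of \cite[Section 3.2]{FM}, the numbers $1,3,\dots,d$ are the weights of the $\U(1)$-representation $\Sym^d\R^2$, and $d!!$ is its multiplicity.

The coefficient $\hat f(j)$ is in general only a smooth section of $\mathcal O(j)$. However, the top coefficient
\begin{equation}\label{eq:top}
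\hat f(d)=f(\zeta)
\end{equation}
is holomorphic. The idea is to choose $f$ so that every coefficient is almost a top coefficient.

\subsection{Sharpness}

\begin{theorem}\label{thm:min}
Let $\dd$ satisfy \eqref{eq:dim}. The smallest number of real lines on a generic real complete intersection of multidegree $\dd$ in $\PP^{n+1}$ is $M(\dd)$.
\end{theorem}

\begin{proof}
If some $d_i$ is even, take $f_i$ close to $\|x\|^{d_i}$. Then $X_f$ has no real points.

Suppose that all the $d_i$ are odd. By \eqref{eq:weights} the pull-back of $\E$ to $Q$ is the sum of the $n$ line bundles $\mathcal O(j)$, indexed by the pairs $(i,j)$ with $j$ odd and $1\le j\le d_i$. Since $\deg Q=2$, its Euler number is $2M(\dd)$. Every real line gives two points of $Q$, so a generic $f$ has at least $M(\dd)$ real lines. This is the argument of \cite{FK}.

For each pair $(i,j)$ choose a real form $P_{ij}$ of degree $j$, such that these $n$ forms cut $Q$ transversally in $2M(\dd)$ points. This is possible by the theorems of Bertini and B\'ezout, because real forms are Zariski dense. Put
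\begin{equation}\label{eq:minimal}
f_i=\sum_{j\text{ odd},\ 1\le j\le d_i}\eps^j\,\|x\|^{d_i-j}P_{ij}.
\end{equation}
The exponents $d_i-j$ are even, so $f_i$ is a form of degree $d_i$. On the unit circle of a plane $\|x\|=1$, and $P_{il}$ has no Fourier coefficients of index greater than $l$. So by \eqref{eq:top}
\[ \eps^{-j}\hat f_i(j)=P_{ij}(\zeta)+\sum_{l>j}\eps^{l-j}\hat P_{il}(j). \]
Multiplying the summands of $\E$ by nonzero constants changes neither the zeros of a section nor their simplicity. After this rescaling, the section defined by $f$ converges in the $C^1$ topology to the holomorphic section $(P_{ij})$ as $\eps\to0$. The limit has exactly $2M(\dd)$ zeros, all of them simple, and $Q$ is compact. So the same is true for small $\eps\ne0$.

Thus $X_f$ has exactly $M(\dd)$ real lines, all simple. By compactness this persists under small perturbations of $f$, and we can make $f$ generic.
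\end{proof}

\section{Applications for enumerative problems}\label{sec:applications}

\subsection{Wall crossing}

We show that along a general path the lines degenerate one pair at a time. For hypersurfaces, the existence of an equation with a single double line goes back to Harris \cite{Ha}. We use instead the tangent space argument familiar from the biduality theorem, which works for all multidegrees.

\begin{lemma}\label{lem:wall}
Let $\dd\ne(3),(2,2)$. The set of $f\in A_\C$ with at least two distinct non-simple lines has codimension at least $2$.
\end{lemma}

\begin{proof}
We work over $\C$ and put $m=\dim A$. The variety $I=\{(f,L):f|_L=0\}$ is a vector bundle over the Grassmannian, of total dimension $m$. Let $\pi:I\to A$ be the projection.

Let $I_0\subset I$ consist of the pairs for which $df_1(p),\dots,df_k(p)$ are linearly dependent at some point $p\in\PP(L)$. For fixed $L$ and $p$, these differentials form an arbitrary element of $\Hom(V/L,\C^k)$, and dependence has codimension $n-k+1$. So $I_0$ has codimension at least $n-k$. By \eqref{eq:dim} we have $2(n-k)=\sum(d_i-1)$. This equals $2$ only in the two excluded cases, so $\dim I_0\le m-2$.

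For $(f,L)\in I$, the derivative of the section is the map
\[ \Delta:\Hom(L,V/L)\to\bigoplus_i\Sym^{d_i}L^*,\qquad (\Delta\xi)_i(p)=df_i(p)(\xi p). \]
The image of $d\pi$ consists of the $h\in A$ with $h|_L\in\operatorname{Im}\Delta$. If $L$ is not simple, then some nonzero
\[ \phi\in\bigoplus_i\Sym^{d_i}L\subset A^* \]
annihilates $\operatorname{Im}\Delta$, and hence the image of $d\pi$.

Let $Z$ be an irreducible component of the variety of triples $(f,L,L')$, where $L\ne L'$ are non-simple lines of $f$. Suppose that its image in $A$ has dimension at least $m-1$. By generic smoothness, at a general point of $Z$ the tangent space of $Z$ maps onto a subspace $T\subset A$ with $\dim T\ge m-1$. The functionals $\phi$ and $\phi'$ belonging to $L$ and $L'$ both vanish on $T$, so they are proportional. Hence
\[ \phi\in\bigoplus_i\bigl(\Sym^{d_i}L\cap\Sym^{d_i}L'\bigr)=\bigoplus_i\Sym^{d_i}(L\cap L'). \]
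So $L\cap L'$ is spanned by a vector $p\neq 0$, and $\phi(h)=\sum c_ih_i(p)$ with constants $c_i$, not all zero. Now $\phi\circ\Delta=0$ says that $\sum c_i\,df_i(p)=0$, that is, $(f,L)\in I_0$. So a general point of $Z$ maps into $\pi(I_0)$, which has dimension at most $m-2$. This is a contradiction.
\end{proof}

\subsection{The complete list}

\begin{theorem}\label{thm:list}
Let $\dd$ satisfy \eqref{eq:dim}, and let $\dd\ne(3),(2,2)$. The numbers of real lines on generic real complete intersections of multidegree $\dd$ in $\PP^{n+1}$ are exactly
\[ M(\dd),\ M(\dd)+2,\ \dots,\ N(\dd)-2,\ N(\dd). \]
\end{theorem}

\begin{proof}
The number of real lines is congruent to $N(\dd)$ modulo $2$, and it lies between $M(\dd)$ and $N(\dd)$. By Theorems \ref{thm:min} and \ref{thm:max} there are generic real $g_0$ and $g_1$ with $M(\dd)$ and $N(\dd)$ real lines. Consider the segment $g_t=(1-t)g_0+tg_1$.

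Move $g_1$ slightly. By Lemma \ref{lem:wall} we can arrange that no $g_t$ has two non-simple lines, since the cone with vertex $g_0$ over a set of codimension $2$ has positive codimension. We can also arrange that the segment is transversal to $\pi:I(\R)\to A$. This follows from the parametric transversality theorem, because $(t,g_1)\mapsto g_t$ is a submersion for $t\ne0$ and $g_0$ is a regular value of $\pi$. Then
\[ \Gamma=\{(t,L)\in[0,1]\times\Gr_2(V): g_t|_L=0\} \]
is a compact one-dimensional manifold with boundary over $t=0,1$.

The critical points of $t:\Gamma\to[0,1]$ are the non-simple real lines. Only finitely many $g_t$ fail to be generic, and over each of them there is at most one critical point. On both sides of a critical point, $t$ is strictly monotone along $\Gamma$. So when $t$ passes such a value, the number of real lines changes by $0$ or $\pm2$. It therefore takes every value of the right parity between $M(\dd)$ and $N(\dd)$.
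\end{proof}

\begin{remark}
The two excluded cases do have gaps. Their lists are classical: $3,7,15,27$ for cubic surfaces and $0,4,8,16$ for intersections of two quadrics in $\PP^4$ (see \cite{Sch}, \cite{Wa}). They are also the only problems on lines whose monodromy group does not contain the alternating group \cite{HK}.
\end{remark}

\begin{example}
For the five Calabi--Yau threefolds which are complete intersections in projective space, and for the septic fourfold, we obtain the following lists.
\[
\begin{array}{c|c|l}
\dd&\text{ambient space}&\text{numbers of real lines}\\ \hline
(5)&\PP^4&15,17,\dots,2875\\
(3,3)&\PP^5&9,11,\dots,1053\\
(2,4)&\PP^5&0,2,\dots,1280\\
(2,2,3)&\PP^6&0,2,\dots,720\\
(2,2,2,2)&\PP^7&0,2,\dots,512\\
(7)&\PP^5&105,107,\dots,698005
\end{array}
\]
\end{example}

\subsection{Signs and Schubert conditions}

The real lines on a generic hypersurface of degree $2n-1$ in $\PP^{n+1}$ carry intrinsic signs \cite{FK}, \cite{OT}. Normalize them so that the numbers $n_+$ and $n_-$ of positive and negative lines satisfy $n_+-n_-=(2n-1)!!$. Okonek and Teleman observed that $n_-$ is always even for cubic surfaces, and asked how these numbers behave under wall crossing. By Theorem \ref{thm:list} no such restriction holds in higher dimensions.

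\begin{corollary}
For $n\ge3$, the number $n_-$ takes every integer value from $0$ to $\frac12\bigl(N(2n-1)-(2n-1)!!\bigr)$. \qed
\end{corollary}

When the lines move in a family, we can cut it down by Schubert conditions.

\begin{corollary}
Let $d_1,\dots,d_k\ge1$, and let $\lambda_1,\dots,\lambda_l$ be partitions fitting in a $2\times n$ rectangle, with $\sum(d_i+1)+\sum|\lambda_j|=2n$. There are a real complete intersection of multidegree $(d_1,\dots,d_k)$ in $\PP^{n+1}$ and real flags such that its variety of lines and the Schubert varieties of types $\lambda_j$ meet transversally, in real points only.
\end{corollary}

\begin{proof}
The Schubert condition $(a,b)$ is expressed by $C(z_1)\cdots C(z_b)P(\{z_{b+1},\dots,z_{a+1}\})$ with linear letters, where we omit the point condition if $a=b$. Its class is the Schubert class $\si_{11}^b\si_{a-b}$. Let $\Si$ consist of these conditions and the chains $C(f_i)$. For general values, the Kleiman--Bertini theorem and Proposition \ref{prop:chern} show that the complex intersection is transversal and has $N(\Si)$ points. A simple solution of $\Si$ is determined by its line, since the auxiliary points are cut out by linear equations. Now apply Proposition \ref{prop:general}.
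\end{proof}

\begin{remark}
We have treated only lines. Signed counts exist for higher dimensional linear subspaces as well \cite{FK3}, but neither of our constructions extends to them as it stands. In Lemma \ref{lem:chain} we used that a hyperplane meets a line in a single point, and in Theorem \ref{thm:min} that oriented planes form a complex manifold. We do not know whether the two bounds are sharp in that setting.
\end{remark}

\end{document}
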